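# Diagonalization of local Hamiltonians and finite element matrices in nearly optimal time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Writing down all eigenvectors of a matrix of order $n$ takes $n^2$ operations, but the known ways of orthogonalizing them cost at least a dense matrix product. We show that this extra cost can be avoided for local operators in two and three dimensions. All eigenpairs, with residuals and loss of orthogonality at most $\varepsilon$, can be computed by a randomized algorithm in $n^2\operatorname{polylog}(n/\varepsilon)$ bit operations, with no assumption on gaps or multiplicities. The eigenvalues alone can be computed in subquadratic time. The proof builds on the quasi-orthogonality of Dai, Li, Yang and Zhou: clusters of eigenvectors are obtained independently from shifted source problems and are never orthogonalized.

## 1. Introduction

Electronic structure calculations and vibration analysis lead to Hermitian eigenvalue problems $Au=\lambda Bu$ of large order $n$, in which the number $N$ of wanted eigenpairs is often proportional to $n$. For finite elements, finite differences and tight-binding models, the matrices are local. Their graphs have separators of size $O(n^\gamma)$, with $\gamma=1/2$ in two dimensions and $\gamma=2/3$ in three.

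The output has $nN$ entries, whereas orthogonalizing it costs $nN^2$ operations. This is the source of the cubic scaling of such calculations. It raises the following question.

> Can the orthonormal eigenvectors of a local matrix be computed to high accuracy in time nearly proportional to the size of the output, whatever the spectrum?

For tridiagonal matrices this goal was reached by Gu and Eisenstat [14], whose method is analyzed further in [26], and by Dhillon and Parlett [8]. To our knowledge, the question has remained open in dimensions two and three.

Let $m^\omega$ be the cost of multiplying matrices of order $m$. Dense diagonalization takes about $n^\omega$ bit operations [4, 25]. One sparse factorization costs $n^{\omega\gamma}$ [11, 16, 21], so one factorization per eigenvalue costs $n^{1+\omega\gamma}$. The same count appears in Reif's parallel algorithm for the characteristic polynomial [23]. Spectrum slicing [13, 22] shares a factorization among $k$ eigenvalues, but its Rayleigh–Ritz steps leave a total of $(n/k)(n^{\omega\gamma}+nk^{\omega-1})$. Rank-structured divide and conquer [20], applied to a grid, finds the eigenvalues in about $n^{1+2\gamma}$ operations and then needs $n^{1+\gamma}$ for each eigenvector.

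The table gives the resulting exponents of $n$ for $N=n$ and $\omega=2.372$. The three middle rows are our operation counts for these strategies and ignore precision.

| Method | Eigenpairs, 2D | Eigenpairs, 3D | Eigenvalues, 2D | Eigenvalues, 3D |
|---|---|---|---|---|
| Dense diagonalization | 2.372 | 2.372 | 2.372 | 2.372 |
| One factorization per eigenvalue | 2.186 | 2.582 | 2.186 | 2.582 |
| Slicing with the best $k$ | 2.051 | 2.158 | 2.051 | 2.158 |
| Rank-structured divide and conquer | 2.5 | 2.667 | 2 | 2.334 |
| This paper (bit operations) | **2** | **2** | **1.686** | **1.915** |

This paper answers the question affirmatively, up to logarithmic factors. We start from the analysis of the parallel orbital-updating approach by Dai, Li, Yang and Zhou [5]. There, each cluster of eigenfunctions is updated on its own by shifted source problems. The results are *quasi-orthogonal*, that is, close to an exactly orthonormal family, and a polar decomposition connects them with orthonormal bases. That paper proves convergence for separated clusters of known multiplicity and does not study complexity.

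We use quasi-orthogonality to dispense with orthogonalization between clusters. Two obstacles then remain. First, an eigenvalue may have multiplicity of order $n$, as on the kagome lattice, so that small clusters need not exist. Second, the projected problem inside each cluster is still too expensive. A tiny random diagonal perturbation removes the first obstacle. For the second, we apply the polar decomposition to a short sketch of the unknown eigenvectors. This gives a small matrix with exactly the eigenvalues of the cluster. It also gives right-hand sides from which the source problems produce the eigenvectors themselves. No Gram matrix of long vectors is formed.

Most of the individual tools are known. Random perturbation and spectral bisection underlie the dense algorithms [4, 7, 25]. Small pencils built from probed resolvents go back to Sakurai and Sugiura [24]. We also use selected inversion [10, 15], selected columns of density matrices [6], leverage score sampling [9], and the randomized Hadamard transform [1]. What is new is a combination of these tools that attains the output bound, together with its analysis in finite precision.

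Section 2 fixes the setting. Section 3 treats quasi-orthogonality and the compression of a cluster. Section 4 contains the algorithm and the main results, Theorem 4.5 and Corollary 4.6. Section 5 discusses their limits, and Appendix A holds the longer proofs.

## 2. Preliminaries

### Eigenvalue problem

We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\log$ for the logarithm to base two. Let $A,B$ be Hermitian matrices of order $n$ with

$$\|A\|\le1,\qquad \kappa^{-1}I\le B\le I,$$

where the integer $\kappa$ is given. Set $\|v\|_B=(v^*Bv)^{1/2}$. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of the pencil $(A,B)$, and let $\mathcal I$ be any set of $N$ consecutive indices.

For $\varepsilon\in(0,1)$, an *$\varepsilon$-solution* consists of a real matrix $\tilde\Lambda=\operatorname{diag}(\tilde\lambda_i)_{i\in\mathcal I}$ and an $n\times N$ matrix $\tilde U$ with

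$$\max_{i\in\mathcal I}|\tilde\lambda_i-\lambda_i|\le\varepsilon,\qquad \|\tilde U^*B\tilde U-I\|\le\varepsilon,\qquad \|A\tilde U-B\tilde U\tilde\Lambda\|\le\varepsilon. \tag{2.1}$$

### Cost model

Let $\nu$ be the least power of two with $\nu\ge100n\kappa/\varepsilon$. The notation $\tilde O$ hides fixed powers of $\log\nu$. The entries of $A$ and $B$ can be read to any required precision.

Fix $\omega\in(2,3]$ strictly larger than the exponent of matrix multiplication. One may take $\omega=2.372$ [2], or $\omega=3$ with classical multiplication. A recursive bilinear algorithm multiplies two $m\times m$ matrices of $b$-bit integers exactly, with $m^\omega(b+\log m)^{O(1)}$ bit operations in $(b+\log m)^{O(1)}$ parallel steps.

A quantity is *computable at cost $C$* if, for every integer $b\ge\log\nu$, it can be obtained with error at most $2^{-b}$ by $Cb^{O(1)}$ bit operations in $b^{O(1)}$ parallel steps.

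### Dissections

The graph of the pencil joins $v\ne w$ whenever $A_{vw}\ne0$ or $B_{vw}\ne0$.

**Definition 2.1.** A *dissection* is a rooted binary tree with $O(n)$ nodes and depth $O(\log n)$, with two vertex sets $S_\alpha,\partial_\alpha$ at each node $\alpha$. Write $D_\alpha$ for the union of the sets $S_\beta$ over the subtree rooted at $\alpha$, and put $F_\alpha=S_\alpha\cup\partial_\alpha$. We require that:

1. the sets $S_\alpha$ partition the vertices;
2. every neighbor of a vertex of $D_\alpha$ lies in $D_\alpha\cup\partial_\alpha$;
3. $\partial_{\rm root}=\emptyset$, and $\partial_\beta\subset F_\alpha$ for every child $\beta$ of $\alpha$.

The quantities

$$\Gamma=\sum_\alpha|F_\alpha|^\omega,\qquad \Phi=\sum_\alpha|F_\alpha|^{\omega-1}$$

measure the cost of a factorization and the amortized cost of one right-hand side. By condition 1 and the monotonicity of $\ell^p$ norms,

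$$n\le\Phi\le\Gamma,\qquad \Gamma^{1-1/\omega}\le\Phi. \tag{2.2}$$

Let $\gamma\in[1/2,1)$. A graph is *$\gamma$-separable*, with constants $c$ and $\theta<1$, if the vertices of each induced subgraph of order $m$ split into sets $X,Y_1,Y_2$ such that $|X|\le cm^\gamma$, $|Y_i|\le\theta m$, and no edge joins $Y_1$ to $Y_2$. The next statement is a form of generalized nested dissection [16], and Appendix A.1 proves it.

**Proposition 2.2.** *Recursive separation of a $\gamma$-separable graph gives a dissection with*

$$\Gamma=\tilde O(n^{\omega\gamma}),\qquad \Phi=\tilde O\big(n+n^{(\omega-1)\gamma}\big).$$

### Examples

Planar graphs [17] and graphs excluding a fixed minor [3] are $\frac12$-separable. For fixed $d\ge2$, the following graphs are $(1-\frac1d)$-separable [18]:

- the graphs of shape-regular simplicial meshes in $\mathbb R^d$;
- the graphs of finite-range Hamiltonians in $\mathbb R^d$ with a bounded number of orbitals in each unit ball.

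The cited separator algorithms build the dissection in time $\tilde O(n)$ for planar graphs and $\tilde O(n^{3/2})$ for graphs excluding a minor. In the geometric cases they take randomized time $\tilde O(n)$, given the coordinates. For finite elements of fixed degree on simplices, a diagonal scaling makes $\kappa=O(1)$ [28].

### Two probabilistic estimates

The first estimate is due to Minami [19]. See [12] for general Hermitian $H_0$.

**Proposition 2.3.** *Let $H_0$ be Hermitian of order $n$. Let $E$ be diagonal, with independent and identically distributed real entries of density at most $\rho$. For an interval of length $\ell$, the probability that $H_0+E$ has at least two eigenvalues in it, counted with multiplicity, is at most $(\pi\rho n\ell)^2$.*

The second is the matrix Chernoff inequality [27].

**Proposition 2.4.** *Let $X_j$ be finitely many independent random Hermitian $r\times r$ matrices with $0\le X_j\le RI$ and $\sum_j\mathbb EX_j=I$. Then $\sum_jX_j\ge\frac12I$ with probability at least $1-re^{-1/(8R)}$.*

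## 3. Quasi-orthogonality and compression

We take the following notion from [5], omitting the normalization of the vectors.

**Definition 3.1.** Vectors $v_1,\dots,v_N$ are *$\delta$-quasi-orthogonal* if there are $B$-orthonormal vectors $u_1,\dots,u_N$ with $\|v_j-u_j\|_B\le\delta$ for all $j$.

If $V$ has such columns, then $B^{1/2}V$ is within $\sqrt N\delta$ of an isometry. Hence

$$\|V^*BV-I\|\le2\sqrt N\delta+N\delta^2. \tag{3.1}$$

Thus the vectors can be computed separately, provided that they all aim at the same orthonormal family. The factor $\sqrt N$ costs only $O(\log N)$ extra bits.

### A common orthonormal family

We fix that family by splitting all multiple eigenvalues. Draw a diagonal matrix $E$ with independent entries uniform on $\nu^{-7}\mathbb Z\cap[-\nu^{-1},\nu^{-1})$. Independently, draw $\tau$ uniformly from $\nu^{-8}\mathbb Z\cap[0,\nu^{-5})$. Define the matrix and the grid

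$$\hat A=A+E+3\kappa B,\qquad \mathcal G=(\tau+\nu^{-5}\mathbb Z)\cap[\tfrac12,6\kappa].$$

The pencil $(\hat A,B)$ has the same graph as $(A,B)$. Denote its eigenvalues by $\mu_1\le\dots\le\mu_n$ and its $B$-orthonormal eigenvectors by $u_1,\dots,u_n$. The min-max principle gives

$$\kappa\le\mu_i\le5\kappa,\qquad |\mu_i-3\kappa-\lambda_i|\le\kappa/\nu. \tag{3.2}$$

The following proposition is proved in Appendix A.2.

**Proposition 3.2.** *With probability at least $1-2/\nu$, all gaps $\mu_{i+1}-\mu_i$ exceed $\nu^{-5}$, and every point of $\mathcal G$ has distance at least $\nu^{-8}$ from every $\mu_i$.*

A *cluster* is a set $J$ of consecutive indices. On the event of Proposition 3.2, every cluster has the form $\{i:t<\mu_i<t'\}$ with $t,t'\in\mathcal G$.

### Compression of a cluster

Consider any Hermitian definite pencil $(A',B')$. Let the diagonal matrix $\Delta$ contain its $r$ eigenvalues in $(t,t')$, and let $V$ contain the corresponding $B'$-orthonormal eigenvectors. The *density matrices* of the interval are

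$$\Pi=VV^*,\qquad \Xi=V\Delta V^*.$$

They can be reached through source problems without knowing $V$. The next identity recovers $V$ from them.

**Proposition 3.3.** *Let $\Omega$ be a matrix such that $W=\Omega^*V$ has full column rank. Let $W=Q(W^*W)^{1/2}$ be the polar decomposition, so that $Q^*Q=I$. With $^+$ denoting the pseudoinverse, put*

$$T=\big((\Omega^*\Pi\Omega)^+\big)^{1/2},\qquad H=T(\Omega^*\Xi\Omega)T. \tag{3.3}$$

*Then*

$$H=Q\Delta Q^*,\qquad V=\Pi\,\Omega\,TQ. \tag{3.4}$$

*Proof.* Let $W=Y\Sigma Z^*$ be a thin singular value decomposition. Since $\Omega^*\Pi\Omega=WW^*$, we have $T=Y\Sigma^{-1}Y^*$ and $TW=YZ^*=Q$. Therefore $H=TW\Delta W^*T=Q\Delta Q^*$, and $\Pi\Omega TQ=V(TW)^*Q=V$. ∎

The order of evaluation in (3.4) matters. Multiplying the tall matrix $\Pi\Omega$ by $TQ$ would cost as much as orthogonalizing the cluster. We instead apply a fast $\Omega$ to the small matrix $TQ$, and then solve the source problems a second time.

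### Probes

Suppose that $V$ has $m\le2n$ rows and $r\le n$ columns, with $I\le V^*V\le\kappa I$. This last condition holds when $\kappa^{-1}I\le B'\le I$. We call $\Omega$ an *admissible probe* if

$$\|\Omega\|^2\le\nu,\qquad (2\nu)^{-1}I\le W^*W\le\nu I. \tag{3.5}$$

Given scores $\ell_v>0$, let $p_v$ be $\min\{1,24\ell_v\log\nu\}$ rounded up to a multiple of $1/\nu$. *Sampling with scores $\ell_v$* means putting each index $v$ into a set $\mathcal S$ independently with probability $p_v$. We use two kinds of probes.

- **Hadamard probe.** Let $\hat m$ be the least power of two with $\hat m\ge m$. Sample from $\{1,\dots,\hat m\}$ with the constant score $20r\log\nu/\hat m$. The map $\Omega^*$ pads a vector with zeros, multiplies its entries by independent random signs, applies the $\pm1$ Walsh–Hadamard matrix, and keeps the entries in $\mathcal S$.
- **Coordinate probe.** Sample with any scores satisfying $\Pi_{vv}<\ell_v\le\Pi_{vv}+1/\nu$. The map $\Omega^*$ keeps the entries in $\mathcal S$.

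Either probe, or its adjoint, is applied to a vector with $\tilde O(m)$ additions. Appendix A.3 establishes the following.

**Proposition 3.4.** *With probability at least $1-\nu^{-2}$, a Hadamard probe is admissible and has $\tilde O(r)$ columns. With the same probability, a coordinate probe is admissible and has $\tilde O(\kappa r)$ columns.*

## 4. Complexity and error estimates

### 4.1. Algorithm framework

We first describe the method in terms of exact quantities. The cluster size is

$$k=\min\{N,\lceil\Gamma^{1/\omega}\rceil\},$$

so that a dense problem of order $k$ costs no more than one sparse factorization.

**Algorithm 4.1.**

1. Draw $E$ and $\tau$. Divide $\mathcal I$ into $q=\lceil N/k\rceil$ clusters of size at most $k$. For all these clusters $J$ in parallel, call Steps 2–4 with $(A',B')=(\hat A,B)$.
2. Find $t,t'\in\mathcal G$ that enclose exactly the $\mu_i$ with $i\in J$. Let $\Pi,\Xi$ be the density matrices of $(A',B')$ for $(t,t')$. Draw a Hadamard probe $\Omega$, and form $T$ and $H$ by (3.3).
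3. If $|J|=1$, take $\operatorname{tr}H$ as the eigenvalue and set $Q=He_v/\|He_v\|$, where $H_{vv}\ge1/\nu$. Otherwise, split $J$ into two halves and call Steps 2–4 on both in parallel, with the pencil $(H,I)$. Collect the returned eigenvalues, and collect the returned vectors in $Q$.
4. Return the eigenvalues and the columns of $\Pi(\Omega(TQ))$.

The final eigenvalues are shifted by $-3\kappa$. In the *eigenvalue variant*, the $q$ outermost calls use coordinate probes, and no vectors are formed in Steps 3 and 4.

#### Step 2

The number of eigenvalues in an interval is $\operatorname{tr}(B'\Pi)$. Counting from the first grid point, we find $t$ and $t'$ by bisection on $\mathcal G$ with $O(\log\nu)$ counts. In an inner call, the eigenvalues above the first grid point are those of the parent cluster, so their indices are known.

#### Step 3

The order of every $H$ is at most the least power of two that is at least $n$, and hence at most $2n$. If $|J|=1$, then $\operatorname{tr}H\ge1$, so some diagonal entry is at least $1/(2n)$. A suitable $v$ therefore exists and can be recognized from an approximation of $H$.

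**Proposition 4.2.** *With probability at least $1-3/\nu$, the event of Proposition 3.2 occurs and all probes satisfy the conclusions of Proposition 3.4. In that case the outermost calls return $\mu_i$ and, up to a factor of modulus one, $u_i$, for every $i\in\mathcal I$.*

*Proof.* There are at most $2N\le\nu$ calls. Each probe is drawn after the matrix $V$ that it must preserve has been determined. A union bound gives the probability.

By (3.4), the nonzero eigenvalues of $H$ are the simple eigenvalues $\mu_i$, $i\in J$, and their eigenvectors are the columns of the polar factor. By induction on $|J|$, Step 3 finds these columns up to factors of modulus one. By (3.4) again, Step 4 maps them to the eigenvectors of $(A',B')$, with the same factors. ∎

### 4.2. Shifted-inverse based realization

To evaluate density matrices we use a standard quadrature for the sign function. Appendix A.4 verifies the constants.

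**Lemma 4.3.** *For an integer $b\ge\log\nu$, put $y_l=e^{l/b}$, $w_l=2y_l/(\pi b)$ and*

$$\sigma(x)=\sum_{|l|\le10b^2}\frac{w_l\,x}{x^2+y_l^2}.$$

*Then $|\sigma(x)-\operatorname{sign}x|\le2^{-b}$ for all real $x$ with $\nu^{-9}\le|x|\le\nu^2$.*

The poles of $\sigma$ are not real. This allows the shifted systems to be factored in the order given by the dissection, without pivoting. Appendix A.5 derives the following bounds.

**Proposition 4.4.** *Let $(A',B')$ be a Hermitian pencil of order at most $2n$, with $\|A'\|\le\nu$, $\kappa^{-1}I\le B'\le I$, and eigenvalues in $[-\nu,\nu]$. Let a dissection with parameters $\Gamma,\Phi$ be given. Let $t<t'$ lie in $[-\nu,\nu]$, at distance at least $\nu^{-9}$ from all eigenvalues. Then, for each of $\Pi$ and $\Xi$:*

*(a) the entries on the diagonal and on the edges of the graph are computable at cost $\Gamma$;*

*(b) the principal submatrix on a given set $\mathcal S$ is computable at cost $\Gamma+|\mathcal S|^\omega$;*

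*(c) the product with a given matrix with $r$ columns and norm $\nu^{O(1)}$ is computable at cost $\Gamma+r\Phi$.*

A dense pencil of order $m$ has a dissection with one node, for which $\Gamma=m^\omega$ and $\Phi=m^{\omega-1}$. Thus Proposition 4.4 also serves the inner calls. We arrive at the main theorem, whose proof occupies Appendix A.6.

**Theorem 4.5.** *Given a dissection, Algorithm 4.1 can be carried out with*

$$\tilde O(\Gamma+N\Phi)$$

*bit operations, and it returns an $\varepsilon$-solution with probability at least $1-\varepsilon$. With the same probability, the eigenvalue variant returns all $\lambda_i$, $i\in\mathcal I$, with error at most $\varepsilon$, using*

$$\tilde O\big(\kappa^\omega(\Gamma+N\Gamma^{1-1/\omega})\big)$$

*bit operations. Both run in $\tilde O(1)$ parallel steps. The output is real if $A$ and $B$ are real.*

In the first bound, $\varepsilon$ and $\kappa$ enter only through logarithms.

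**Corollary 4.6.** *Let the graph of $(A,B)$ be $\gamma$-separable, with the dissection of Proposition 2.2. The following bounds count bit operations and hold with success probability at least $1-\varepsilon$.*

*(a) If $(\omega-1)\gamma\le1$, then an $\varepsilon$-solution for any $N$ consecutive eigenpairs is computed in $\tilde O(n^{\omega\gamma}+nN)$. In particular, all eigenpairs are computed in $\tilde O(n^2)$ for $\gamma=1/2$ with classical multiplication, and for $\gamma=2/3$ with any $\omega\le5/2$.*

*(b) If $\kappa=O(1)$, then all eigenvalues are computed to accuracy $\varepsilon$ in $\tilde O(n^{1+(\omega-1)\gamma})$. This is $\tilde O(n^{1.686})$ for $\gamma=1/2$ and $\tilde O(n^{1.915})$ for $\gamma=2/3$.*

*Proof.* Insert Proposition 2.2 into Theorem 4.5. In (a) we have $\Phi=\tilde O(n)$ and $\omega\gamma\le1+\gamma<2$. In (b) we have $n^{\omega\gamma}\le n^{1+(\omega-1)\gamma}$. ∎

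For $N=n$, the cost of constructing the dissection is negligible in all the examples of Section 2. With $\omega=2.372$, the bound in (a) matches the size of the output, up to logarithms, as soon as $N\ge n^{0.186}$ in two dimensions and $N\ge n^{0.582}$ in three.

**Remark 4.7.** For a pencil of bandwidth $w$, repeated removal of $w$ central indices gives a dissection with $O(n/w)$ nodes and $|F_\alpha|=O(w)$. Theorem 4.5 then yields all eigenpairs in $\tilde O(n^2w^{\omega-2})$ bit operations. This interpolates between the tridiagonal bound $n^2$ and the dense bound $n^\omega$.

## 5. Concluding remarks

For local operators in two and three dimensions, computing an accurate orthonormal eigenbasis costs no more than writing it down, up to logarithmic factors. The computed vectors are accurate eigenvectors of a pencil that differs from $(A,B)$ only on the diagonal of $A$.

The result has limits. The algorithm is randomized, and the logarithmic factors have not been optimized, so we make no claim about practical running times. In three dimensions the quadratic bound needs fast matrix multiplication, and classical multiplication gives $\tilde O(n^{7/3})$. The subquadratic bound for eigenvalues needs a well-conditioned $B$. For sparse graphs without small separators, the method does not improve on $n^\omega$.

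## Appendix A. Detailed proofs

### A.1. Proof of Proposition 2.2

Choose a constant $m_0$ such that $\theta m+cm^\gamma\le\frac{1+\theta}2m$ for $m>m_0$. Assign a region $R_\alpha$ to each node, starting with all vertices at the root. If $|R_\alpha|>m_0$, separate it into $X_\alpha,Y_1,Y_2$, and give the children the regions $X_\alpha\cup Y_1$ and $X_\alpha\cup Y_2$. Otherwise $\alpha$ is a leaf, and we put $X_\alpha=R_\alpha$. The regions are nonempty and shrink geometrically, so the depth is $L=O(\log n)$.

Let $\partial_\alpha$ consist of the vertices of $R_\alpha$ that lie in $X_\beta$ for some proper ancestor $\beta$. Put $S_\alpha=X_\alpha\setminus\partial_\alpha$. A vertex follows a single path from the root until it first enters some $X_\alpha$, and all its neighbors stay in the regions along that path. This gives conditions 1 and 2 of Definition 2.1, with $D_\alpha=R_\alpha\setminus\partial_\alpha$. Condition 3 holds because $F_\alpha=X_\alpha\cup\partial_\alpha$.

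Give the root the mass $n$, and divide the mass of each node between its children in proportion to the sizes of their regions. The ratio of $|R_\alpha|$ to the mass of $\alpha$ is then

$$\prod_\beta\Big(1+\frac{|X_\beta|}{|R_\beta|}\Big)\le\exp\Big(c\sum_\beta|R_\beta|^{\gamma-1}\Big)=O(1),$$

where $\beta$ runs over the proper ancestors of $\alpha$. Hence the regions on any one level have total size $O(n)$, and so do the regions at the leaves. It follows that there are $O(n)$ nodes and that $\sum_\alpha|R_\alpha|=\tilde O(n)$.

Charge each $v\in F_\alpha$ to the lowest node $\beta$, among $\alpha$ and its ancestors, with $v\in X_\beta$. Let $m_{\alpha\beta}$ be the number of vertices so charged. For fixed $\beta$ and $v$, the nodes $\alpha$ that make this charge lie on at most two downward paths from $\beta$. Thus $\sum_\alpha m_{\alpha\beta}\le(2L+1)|X_\beta|$.

Put $p=1/\gamma\in(1,2]$, so that $|X_\beta|^p=O(|R_\beta|)$. By Hölder's inequality,

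$$\sum_\alpha|F_\alpha|^p\le(L+1)^{p-1}\sum_{\beta}\sum_\alpha m_{\alpha\beta}^p\le(L+1)^{p-1}(2L+1)^p\sum_\beta|X_\beta|^p=\tilde O(n).$$

Consequently $\sum_\alpha|F_\alpha|^a$ is $\tilde O(n)$ for $0<a\le p$, and $\tilde O(n^{a\gamma})$ for $a\ge p$. Take $a=\omega$ and $a=\omega-1$. ∎

### A.2. Proof of Proposition 3.2

Realize $E$ by rounding down the entries of a diagonal matrix $E_0$, which are independent and uniform on $[-\nu^{-1},\nu^{-1})$. Their density is $\nu/2$.

Let $\eta=2\nu^{-5}$. The eigenvalues of $(A+E_0,B)$ lie in $[-2\kappa,2\kappa]$. If two of them differ by at most $\eta$, then both lie in $[t-\eta,t+\eta]$ for one of at most $7\kappa/\eta$ fixed points $t\in\eta\mathbb Z$. Now

$$A+E_0-tB=B^{1/2}\big(B^{-1/2}(A+E_0)B^{-1/2}-tI\big)B^{1/2}.$$

Since $0<B\le I$, this congruence does not increase the modulus of any ordered eigenvalue, by the min-max principle. So $A-tB+E_0$ has two eigenvalues in $[-\eta,\eta]$. By Proposition 2.3 and a union bound, this happens with probability at most

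$$\frac{7\kappa}{\eta}(\pi\nu n\eta)^2\le140\,\kappa n^2\nu^{-3}\le\nu^{-1}.$$

Replacing $E_0$ by $E$ moves each eigenvalue by at most $\kappa\nu^{-7}$. Outside the above event, all gaps therefore exceed $\nu^{-5}$.

Now fix $E$. There are $\nu^3$ possible values of $\tau$. For each $i$, at most two of them put a grid point at distance less than $\nu^{-8}$ from $\mu_i$. The second assertion thus fails with probability at most $2n\nu^{-3}\le\nu^{-1}$. ∎

### A.3. Proof of Proposition 3.4

We begin with the sampling. Let $Z$ have $r$ orthonormal columns and at most $4n$ rows $z_v^*$, with $\|z_v\|^2\le\ell_v$. The matrices $\mathbf 1_{v\in\mathcal S}\,z_vz_v^*/p_v$ have expectations summing to $I$. Those with $p_v<1$ have norm at most $R=1/(24\log\nu)$. Those with $p_v=1$ are deterministic and can be split into pieces of norm at most $R$. Since $p_v\ge1/\nu$, Proposition 2.4 gives

$$\sum_{v\in\mathcal S}z_vz_v^*\ge(2\nu)^{-1}I \tag{A.1}$$

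except with probability $r\nu^{-3}$.

Moreover, $\mathbb Ee^{|\mathcal S|}\le e^{2\sum p_v}$ and $\sum p_v\le24\log\nu\sum\ell_v+1$. By Markov's inequality,

$$|\mathcal S|\le48\log\nu\sum_v\ell_v+2+3\log\nu \tag{A.2}$$

except with probability $\nu^{-3}$.

Put $Y=V(V^*V)^{-1/2}$. For a coordinate probe, take $Z=Y$. Since $V^*V\ge I$, we have $YY^*\le\Pi$, so the scores bound the squared row norms. Their sum is at most $\operatorname{tr}\Pi+1\le\kappa r+1$.

For a Hadamard probe, let $Z$ be $\hat m^{-1/2}$ times the transform of $Y$ before rows are discarded. Each entry of $Z$ is a sum of random signs whose coefficients have squared norm $1/\hat m$. Apply Hoeffding's inequality to its real and imaginary parts. The squared modulus of the entry exceeds $20\log\nu/\hat m$ with probability at most $4\nu^{-5}$. So the scores bound all squared row norms except with probability $16n^2\nu^{-5}\le\nu^{-3}$. Their sum is $20r\log\nu$.

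In both cases, (A.1) gives $Y^*\Omega\Omega^*Y\ge(2\nu)^{-1}I$, and hence $W^*W\ge(2\nu)^{-1}V^*V\ge(2\nu)^{-1}I$. Also $\|\Omega\|^2\le4n$ and $\|W\|^2\le4n\kappa\le\nu$. The number of columns is bounded by (A.2). The total failure probability is at most $(r+2)\nu^{-3}\le\nu^{-2}$. ∎

### A.4. Proof of Lemma 4.3

Put $\xi=\ln|x|$, so that $|\xi|\le9\ln\nu\le7b$. The $l$th term of $\sigma(x)$ equals $\operatorname{sign}(x)(\pi b)^{-1}\operatorname{sech}(l/b-\xi)$. Poisson summation gives

$$\frac1{\pi b}\sum_{l\in\mathbb Z}\operatorname{sech}(l/b-\xi)=1+2\sum_{j\ge1}\operatorname{sech}(\pi^2jb)\cos(2\pi jb\xi).$$

The right side differs from $1$ by at most $4\sum_{j\ge1}e^{-\pi^2jb}\le2^{-b-1}$. The terms with $|l|>10b^2$ contribute at most

$$\frac4\pi e^{7b}\int_{10b}^\infty e^{-u}\,du=\frac4\pi e^{-3b}\le2^{-b-1}.$$

Adding the two errors proves the lemma. ∎

### A.5. Proof of Proposition 4.4

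*Reduction to shifted inverses.* Expand

$$f(x)=\tfrac12\big(\sigma(x-t)-\sigma(x-t')\big)=\sum_j\frac{c_j}{x-z_j}.$$

The poles are $t\pm\mathrm iy_l$, with residues $w_l/4$, and $t'\pm\mathrm iy_l$, with residues $-w_l/4$. Since $\sum_jc_j=0$, we also have $xf(x)=\sum_jc_jz_j/(x-z_j)$.

Let $U'$ be a full $B'$-orthonormal eigenvector matrix, with eigenvalue matrix $\Lambda'$. Then $(A'-zB')^{-1}=U'(\Lambda'-zI)^{-1}U'^*$ and $\|U'\|^2\le\kappa$. By Lemma 4.3,

$$\Big\|\Pi-\sum_jc_j(A'-z_jB')^{-1}\Big\|\le\kappa2^{-b},\qquad \Big\|\Xi-\sum_jc_jz_j(A'-z_jB')^{-1}\Big\|\le\kappa\nu2^{-b}.$$

Factors $\nu^{O(1)}$ are absorbed by multiplying $b$ by a constant. There are $O(b^2)$ poles, and $|c_j|$, $|z_j|$ and $|\operatorname{Im}z_j|^{-1}$ are all at most $2^{O(b)}$. It therefore suffices to prove (a)–(c) for $M^{-1}$, where $M=A'-zB'$ and $z$ is one of these poles.

*Elimination.* Let $M_\ell$ be the Schur complement of $M$ on the union of the sets $S_\alpha$ of depth at most $\ell$. Its inverse is the corresponding principal submatrix of $M^{-1}$. Order the vertices of depth $\ell$ first, and write

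$$M_\ell=\begin{pmatrix}K&C\\C'&G\end{pmatrix},\qquad M_{\ell-1}=G-C'K^{-1}C.$$

By Definition 2.1, the sets $D_\alpha$ of depth $\ell$ are mutually nonadjacent, and the outside neighbors of $D_\alpha$ lie in $\partial_\alpha$. Hence $K$ is block diagonal, with blocks $K_\alpha$ on $S_\alpha$. The nonzero blocks of $C$ and $C'$ lie in $S_\alpha\times\partial_\alpha$ and $\partial_\alpha\times S_\alpha$. Eliminating from the leaves to the root thus takes $O(1)$ sums, products and inversions of order at most $|F_\alpha|$ per node.

With $Z=M_{\ell-1}^{-1}$, we have

$$M_\ell^{-1}=\begin{pmatrix}K^{-1}&0\\0&0\end{pmatrix}+\begin{pmatrix}-K^{-1}C\\I\end{pmatrix}Z\begin{pmatrix}-C'K^{-1}&I\end{pmatrix}. \tag{A.3}$$

For (a), formula (A.3) gives the block of $M^{-1}$ on $F_\alpha\times F_\alpha$ from its block on $\partial_\alpha\times\partial_\alpha$. By condition 3, the latter is known from the parent. A sweep from the root therefore gives all these blocks at cost $\Gamma$. By conditions 1 and 2, they contain every diagonal entry and every edge.

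For (b), move the vertices of $\mathcal S$ to the root, and add $\mathcal S\cap D_\alpha$ to $\partial_\alpha$ at every other node. The result is a dissection in which $F_\alpha$ has become $F_\alpha\cup(\mathcal S\cap D_\alpha)$. On each level the sets $\mathcal S\cap D_\alpha$ are disjoint. So the new value of $\Gamma$ is $O(\Gamma+|\mathcal S|^\omega\log\nu)$. The block of $M^{-1}$ at the new root contains the required submatrix.

For (c), apply (A.3) recursively to the given matrix, in one upward and one downward sweep. A node contributes $O(1)$ products of a matrix of order at most $|F_\alpha|$ with $r$ columns. These cost $O(|F_\alpha|^\omega+r|F_\alpha|^{\omega-1})$, and the total is $O(\Gamma+r\Phi)$.

*Precision.* For every vector $x$,

$$|x^*Mx|\ge|\operatorname{Im}z|\,\|x\|^2/\kappa.$$

Thus every principal submatrix of $M$ is invertible, and its inverse has norm at most $\kappa/|\operatorname{Im}z|\le2^{O(b)}$. This justifies the eliminations and gives $\|M_\ell\|\le2^{O(b)}$. Also, $K_\alpha^{-1}$ is a block of the inverse of the principal submatrix on $D_\alpha$, so it obeys the same bound. The intermediate right-hand sides and solutions in (c) are obtained from the given matrix by a bounded number of products with blocks of $M$ and such inverses. They too are bounded by $2^{O(b)}$.

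The computation therefore consists of $O(\log\nu)$ successive batches of operations, each of which amplifies sufficiently small errors by at most $2^{O(b)}$. It suffices to read the data and perform each operation with accuracy $2^{-C_0b\log\nu}$, for a large constant $C_0$.

Finally, a block $K_\alpha$ is inverted by the iteration $X\leftarrow2X-XK_\alpha X$. Start from $aK_\alpha^*$, where $2^{-O(b)}\le a\le\|K_\alpha\|^{-2}$. The residual $I-K_\alpha X$ initially has norm at most $1-2^{-O(b)}$, and each step squares it. So $O(b)$ steps suffice. Each step amplifies rounding errors by at most $2^{O(b)}$. Words of $O(b^2)$ bits are thus enough throughout, and the number of parallel steps is $b^{O(1)}$. ∎

### A.6. Proof of Theorem 4.5

We work on the event of Proposition 4.2, whose probability is at least $1-3/\nu\ge1-\varepsilon$. A run that exceeds the stated cost is stopped.

*Stability of the small problems.* Let $X,Y$ be Hermitian, and let $g$ have Lipschitz constant $L$ on the union of their spectra. Then, in the Frobenius norm,

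$$\|g(X)-g(Y)\|_F\le L\|X-Y\|_F. \tag{A.4}$$

Indeed, if $Xx=ax$ and $Yy=a'y$, then $x^*(g(X)-g(Y))y=(g(a)-g(a'))x^*y$ and $x^*(X-Y)y=(a-a')x^*y$. Sum the squared moduli over two orthonormal eigenbases.

Let $\tilde H$ be Hermitian and within $\nu^{-10}$ of an exact compression $H$. The eigenvalues of $H$ are some of the $\mu_i$ and possibly zero. Hence $\mathcal G$ stays at distance at least $\nu^{-9}$ from the spectra of both matrices. By (A.4), the density matrices of $(\tilde H,I)$ and $(H,I)$ differ by at most $\nu^{O(1)}\|\tilde H-H\|$. Proposition 4.4 applies to $(\tilde H,I)$.

Next let $P=\Omega^*\Pi\Omega$ have order $s$, and let $\tilde P$ be Hermitian and within $\nu^{-10}$ of $P$. By (3.5), the spectrum of $P$ lies in $\{0\}\cup[(2\nu)^{-1},\nu]$. Thus $T=\varphi(P)$, where $\varphi(x)=x^{-1/2}$ for $x>(4\nu)^{-1}$ and $\varphi(x)=0$ otherwise. By (A.4),

$$\|\varphi(\tilde P)-T\|\le\nu^{O(1)}\|\tilde P-P\|.$$

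To evaluate $\varphi(\tilde P)$, write

$$\varphi(\tilde P)=\Theta(\tilde P+I-\Theta)^{-1/2},\qquad \Theta=\tfrac12\Big(I+\operatorname{sign}\big(\tilde P-(4\nu)^{-1}I\big)\Big).$$

Lemma 4.3 gives the sign function. Applied to $\sqrt x$, it also shows that $\sum_lw_l/(x+y_l^2)$ approximates $x^{-1/2}$ with relative error $2^{-b}$ on $[\nu^{-18},\nu^4]$. With the inversions performed as in Appendix A.5, $\varphi(\tilde P)$ is computable at cost $s^\omega$.

*Accumulation of errors.* Evaluate each operation of Algorithm 4.1 on its computed arguments with error at most $2^{-b}$. Symmetrize matrices that should be Hermitian, and discard imaginary parts of quantities that should be real. The operations are:

- evaluations involving the density matrices of the fixed pencil $(\hat A,B)$;
- the matrix functions just discussed;
- traces and products of matrices of norm $\nu^{O(1)}$;
- normalizations of vectors of norm at least $1/\nu$.

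Each is Lipschitz with constant $\nu^{O(1)}$, independent of $b$, within distance $\nu^{-10}$ of its exact arguments. The recursion has depth $O(\log\nu)$, so every chain of dependent numerical values has length $O(\log\nu)$.

Choose $b=C_1\log^2\nu$ with a large constant $C_1$. By induction along these chains, all errors are at most $\nu^{O(\log\nu)}2^{-b}\le\nu^{-10}$. In particular, rounding recovers every count in Step 2 exactly, and the largest computed diagonal entry gives a valid index in Step 3. Absorbing the factors of modulus one into the $u_i$, we obtain

$$|\tilde\mu_i-\mu_i|\le\nu^{-10},\qquad\|\tilde u_i-u_i\|\le\nu^{-10},\qquad i\in\mathcal I. \tag{A.5}$$

For real $A,B$, the exact density matrices, compressions and returned vectors are all real, and hence so is the output.

*The three estimates.* Put $\tilde\lambda_i=\tilde\mu_i-3\kappa$. By (3.2) and (A.5), $|\tilde\lambda_i-\lambda_i|\le2\kappa/\nu\le\varepsilon$.

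Since $B\le I$, the columns of $\tilde U$ are $\nu^{-10}$-quasi-orthogonal, across all clusters at once. So (3.1) gives the second estimate in (2.1).

For the third, write

$$A\tilde U-B\tilde U\tilde\Lambda=\big(\hat A\tilde U-B\tilde U\operatorname{diag}(\tilde\mu_i)\big)-E\tilde U.$$

The bracket vanishes for the exact eigenpairs. By (A.5), its norm is at most $(2\nu\sqrt N+1)\nu^{-10}\le1/\nu$. Also $\|E\tilde U\|\le(\sqrt\kappa+1)/\nu$. The sum is at most $3\kappa/\nu\le\varepsilon$.

*Cost.* Consider one outermost cluster. The bisection costs $\tilde O(\Gamma)$, by Proposition 4.4(a). The Hadamard probe has $s=\tilde O(k)$ columns. By Proposition 4.4(c), the products $\Pi\Omega$ and $\Xi\Omega$ and the final application of $\Pi$ cost $\tilde O(\Gamma+k\Phi)$. The applications of $\Omega$ and $\Omega^*$ cost $\tilde O(nk)$. Forming $T$, $H$ and $TQ$ costs $\tilde O(s^\omega)$.

An inner call on a pencil of order $m$ costs $\tilde O(m^\omega)$. The first two inner calls have $m=s$. At depth $j\ge2$ there are at most $2^j$ calls, each with $m=\tilde O(k/2^j)$. All inner calls together thus cost $\tilde O(s^\omega+k^\omega)$. Since $k^\omega=O(\Gamma)$ and $n\le\Phi$, the whole cluster costs $\tilde O(\Gamma+k\Phi)$.

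The choice of $k$ gives

$$qk\le2N,\qquad q\Gamma\le\Gamma+2N\Gamma^{1-1/\omega}. \tag{A.6}$$

Together with (2.2), this proves the bound $\tilde O(\Gamma+N\Phi)$.

In the eigenvalue variant, Proposition 4.4(a) supplies the scores, and the coordinate probe has $s=\tilde O(\kappa k)$ columns. The matrices $\Omega^*\Pi\Omega$ and $\Omega^*\Xi\Omega$ are principal submatrices, so Proposition 4.4(b) applies. One cluster now costs $\tilde O(\Gamma+(\kappa k)^\omega)=\tilde O(\kappa^\omega\Gamma)$, and (A.6) gives the second bound.

Calls at the same depth are independent, and each takes $\tilde O(1)$ parallel steps apart from its subcalls. The whole algorithm therefore takes $\tilde O(1)$ parallel steps. ∎
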